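\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tth}{\tilde\theta}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The size of molecules]{A Bound on the Size of Molecules\\ which is Uniform in the Nuclear Charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study neutral molecules with $K$ clamped nuclei in non-relativistic quantum mechanics. We prove that every equilibrium configuration has diameter at most $C_K$ and that breaking up the molecule costs at least an energy $c_K>0$, with constants that do not depend on the nuclear charges. This settles the part of the ionization conjecture which predicts that bond lengths stay bounded for heavy elements. In the course of the proof we show that the van der Waals attraction of Lieb and Thirring holds uniformly in the charges. The main tool is a linear response bound on the electric potential by the square root of the Hamiltonian.
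\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some results on molecules with large nuclear charges}

The energy of an atom of nuclear charge $Z$ is of order $Z^{7/3}$ (Lieb and Simon \cite{LS}). The quantities that matter in chemistry are expected to be of order one. Solovej \cite[Section 2]{So16} lists ionization energies, atomic radii and molecular bond lengths among them and refers to this expectation as the ionization conjecture.

Its atomic part was proved in Hartree--Fock theory by Solovej \cite{So03}. For the Schr\"odinger operator, a recent preprint of OpenAI \cite{OAI} bounds the excess charge of atoms and molecules, as well as the first ionization energy and the radius of neutral atoms.

Lieb and Thirring \cite{LT86} showed that suitably oriented neutral systems attract each other at least like $R^{-6}$ at large distances $R$. Consequently, all neutral molecules bind. The interaction at large distances was analyzed further by Morgan and Simon \cite{MS}, Anapolitanos and Sigal \cite{AS}, and Anapolitanos and Lewin \cite{AL}. In these works the nuclear charges are fixed and the constants depend on them. They leave open the possibility that, along a sequence of heavy elements, bond lengths tend to infinity and dissociation energies tend to zero.

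The work on molecules with large charges addresses the repulsion at short distances and gives \emph{lower} bounds on bond lengths. See Solovej \cite{So90} and Ivrii \cite{Iv} for the Schr\"odinger operator, and Samojlow \cite{Sa} and Goto \cite{Go} for mean-field models. These arguments rest on Thomas--Fermi theory, in which molecules do not bind.

Here we bound the size of a molecule from above and its dissociation energy from below. To our knowledge, no such bounds independent of the charges were known, even for diatomic molecules.

\subsection{Definitions and main result}

Consider $K$ nuclei with positive integer charges $Z_j$ at distinct points $R_j\in\R^3$. Put $Z=\sum_jZ_j$, $w(x)=|x|^{-1}$, $V=\sum_jZ_jw(\cdot-R_j)$ and $T=-\frac12\Delta$. The Hamiltonian of $N$ electrons is
$$
H=\sum_{i=1}^N\bigl(T_i-V(x_i)\bigr)+\sum_{i<i'}w(x_i-x_{i'})+\sum_{j<k}Z_jZ_kw(R_j-R_k)
$$
in $\bigwedge^NL^2(\R^3:\mathbb C^2)$. The bottom of its spectrum is denoted by $E_N=E_N(\underline R)$. The energy of the neutral molecule is $e=\inf_{\underline R}E_Z(\underline R)$.

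\begin{Thm}[Size and dissociation energy]\label{size}
For every $K\ge2$ there are $c_K>0$ and $C_K<\infty$ such that, for all $Z_1,\dots,Z_K$,
$$
\max_{j,k}|R_j-R_k|\ge C_K\qquad\text{implies}\qquad E_Z(\underline R)\ge e+c_K .
$$
\end{Thm}

Thus every minimizing configuration has diameter less than $C_K$. Moreover, if the nuclei and electrons are divided in any way into two infinitely distant systems, each containing a nucleus, then the total energy is at least $e+c_K$. For diatomic molecules both constants are universal.

Suppose that the nuclei are divided into rigid \emph{fragments}, labelled by $\alpha$, with total nuclear charges $Z^\alpha$ and energies $E_N^\alpha$. Their energy at infinite separation is
\begin{equation}\label{sigma}
\Sigma=\min\Bigl\{\sum_\alpha E^\alpha_{N_\alpha}:\ \sum_\alpha N_\alpha=Z\Bigr\}.
\end{equation}
We do not assume that the minimum is attained by neutral fragments.

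\begin{Thm}[Interaction at large distances]\label{vdw}
Consider two fragments with $K$ nuclei in total, each contained in a ball of radius $L$. Let $\mathcal E(R)$ be the infimum of $E_Z$ over all orientations of the fragments when the centers of the balls have distance $R$. There are $c,C>0$, depending only on $K$ and $L$, such that
$$
\Sigma-CR^{-1}\le\mathcal E(R)\le\Sigma-cR^{-6}\qquad\text{for all } R\ge C .
$$
\end{Thm}

We make no attempt to compute the constants or to track their dependence on $K$.

\subsection{Strategy of the proof}

Our argument has two parallels with the method by which Frank, Merz, Siedentop and Simon \cite{FMSS} proved the strong Scott conjecture for Chandrasekhar atoms. They control an observable through the response of the energy to it. When a bound in the natural energy space fails, they replace it by one involving a fractional power of the Hamiltonian. We take this response point of view on the electric potential of a molecule, and Proposition \ref{root} below resembles their fractional power bound.

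The energies $E_N$ are non-increasing and eventually constant \cite{Li84}. We put $E_*=\min_NE_N$ and regard $\cH=H-E_*\geq0$ as an operator on Fock space. A \emph{state} $\Gamma$ is a density matrix that commutes with the particle number and has finite mean particle number, kinetic energy and repulsion. Its \emph{excess} is $X(\Gamma)=\tr\cH\Gamma$, its density is $\rho_\Gamma$, and its potential $\phi_\Gamma=V-\rho_\Gamma*w$ is the expectation of
$$
\hat\phi=V-\sum_iw(\cdot-x_i).
$$
Let $\phi^\TF$ be the Thomas--Fermi potential of the neutral molecule, and let
$$
d(x)=\min_j|x-R_j|,\qquad\|u\|_t=t^{-3}\int_{t\le d\le2t}|u|,\qquad\epsilon=10^{-3}.
$$
Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $K$.

The theorems are consequences of four propositions. The first two concern a single molecule of arbitrary shape.

\begin{Prop}\label{screen}
For all states $\Gamma$ and all $0<t\le1/8$,
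\begin{equation}\label{resp}
\|\phi_\Gamma-\phi^\TF\|_t\le Ct^{-1/2}\bigl(X(\Gamma)+t^{-7+\epsilon}\bigr)^{1/2}.
\end{equation}
Moreover, $E_Z\le E_*+C$.
\end{Prop}

Inequality \eqref{resp} is a linear response statement. It is equivalent to the bounds $\cH+\lambda\int\nu(\hat\phi-\phi^\TF)\ge-C\lambda^2t^{-1}-t^{-7+\epsilon}$ for all $\lambda\in\R$ and all $|\nu|\le t^{-3}$ supported in $\{t\le d\le2t\}$.

\begin{Prop}\label{root}
If $\nu$ is real, $|\nu|\le1$ and $\supp\nu\subset\{\frac1{16}\le d\le\frac18\}$, then
$$
\pm\int\nu\hat\phi\le C(\cH+1)^{1/2}.
$$
\end{Prop}

The other two concern the interaction of two or more fragments.

\begin{Prop}\label{lower}
If nuclei in different fragments have distance at least $R\ge C$, then $E_Z\ge\Sigma-C/R$.
\end{Prop}

\begin{Prop}\label{upper}
Let each fragment lie in a ball of radius $L$ and let $(N_\alpha)$ be a minimizer in \eqref{sigma}. There are $c_L,C_L>0$, depending only on $K$ and $L$, and fragments $\alpha\neq\beta$ with the following property. For every $R\ge C_L$ these two fragments can be oriented, with their centers at distance $R$, so that their joint energy with $N_\alpha+N_\beta$ electrons is at most $E^\alpha_{N_\alpha}+E^\beta_{N_\beta}-c_LR^{-6}$.
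\end{Prop}

\begin{proof}[Proof of Theorem \ref{vdw}]
For $R\ge4L$ nuclei in different fragments have distance at least $R/2$. The two bounds are therefore Propositions \ref{lower} and \ref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{size}]
We use Proposition \ref{upper} with $R=C_L$ and send the remaining fragments to infinity. This gives $e\le\Sigma-g(L)$ with $g(L)=c_LC_L^{-6}$, for every collection of at least two fragments of diameter at most $L$.

With $C$ from Proposition \ref{lower}, put $L_0=1$ and $L_{i+1}=\max\{3L_i,C,2C/g(L_i)\}$. Let $\underline R$ have diameter at least $C_K:=L_{K^2}$. One of the intervals $(L_i,L_{i+1})$, $0\le i<K^2$, contains no internuclear distance. The nuclei then form at least two fragments of diameter at most $L_i$ and mutual distance at least $L_{i+1}$. Hence
$$
E_Z(\underline R)\ge\Sigma-C/L_{i+1}\ge e+g(L_i)/2 ,
$$
and we can take $c_K=\min_{i<K^2}g(L_i)/2$.
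\end{proof}

Let us explain where the difficulty lies. Distant fragments are coupled through their fluctuating dipole moments, to which all electrons contribute. Proposition \ref{screen} gives $|\langle A\rangle|\le C\langle\cH+1\rangle^{1/2}$ for $A=\int\nu\hat\phi$. A bound of this type says nothing about $A\otimes A'$ in an entangled state. The natural remedy would be $A^2\le C(\cH+1)$. We do not expect this to hold, since heuristically each dyadic shell of a heavy atom adds a term of order one to the variance of the dipole moment. Proposition \ref{root} lies between these two bounds and passes to tensor products. To prove it we show that two low-energy states with the same electron distribution in an annulus also produce nearly the same field in it. The precision is better than what we can obtain by comparing each state with Thomas--Fermi theory.

The induction over length scales behind Proposition \ref{screen} goes back to Solovej \cite{So03}. The idea of conditioning a correlated state on the positions of some electrons, and of applying Thomas--Fermi comparison arguments to the conditional potential, is taken from \cite{OAI}. Proposition \ref{screen} is closely related to the screening estimates there, and Lemma \ref{bind} below extends to molecules the lower bound on the ionization energy obtained there for atoms. We give full proofs and use no result of \cite{OAI}. The average over orientations in Proposition \ref{upper} is that of Lieb and Thirring \cite{LT86}, but the trial state is different. The use of energy-weighted sum rules is classical; see \cite{BLM}.

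Sections \ref{s2} to \ref{s5} contain the proofs of Propositions \ref{screen} to \ref{upper}, in this order.

\section{The response of the potential}\label{s2}

\subsection{Preliminaries}

Let
$$
D[f]=\tfrac12\int f\,(f*w),\qquad\tau(\rho)=\tfrac3{10}(3\pi^2)^{2/3}\rho^{5/3},\qquad P(\phi)=\frac{(2\phi)_+^{5/2}}{15\pi^2}.
$$
Then $P(\phi)=\sup_{\rho\ge0}(\phi\rho-\tau(\rho))$. The Thomas--Fermi equation reads $\phi^\TF=V-\rho^\TF*w$ with $\rho^\TF=P'(\phi^\TF)$. Let $\phi_j$ be the corresponding potential of the $j$-th nucleus alone, and let $S(r)=\frac{81}8\pi^2r^{-4}$. We use the following facts from \cite{LS,Li81}:
$$
\max_j\phi_j\le\phi^\TF\le\sum_j\phi_j,\qquad0<\phi_j(x)\le\min\{Z_jw(x-R_j),S(|x-R_j|)\},
$$
and $\int P'(\phi_j)=Z_j$. Moreover, by Sommerfeld's asymptotics and scaling, there is a universal $C_*$ such that $Z_j\ge C_*s^{-3}$ implies $\phi_j(x)\ge0.9\,S(|x-R_j|)$ for $|x-R_j|\ge s$. Such a nucleus is called \emph{heavy} at scale $s$.

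A scale $s$ is \emph{regular} if no internuclear distance lies in $[s/10,100s]$. The nuclei then form clusters of diameter less than $s/10$ and mutual distance greater than $100s$. By the pigeonhole principle every interval $[cs,s]$ contains a regular scale.

If $f$ is smooth, tends to zero at infinity and has $\Delta f\in C_c^\infty$, then
\begin{equation}\label{green}
\int f\rho_\Gamma=\sum_jZ_jf(R_j)+\frac1{4\pi}\int\phi_\Gamma\Delta f ,
\end{equation}
and the same formula holds in Thomas--Fermi theory. From $8\pi D[f]=\|\nabla f*w\|_2^2$ and Sobolev's inequality we get
\begin{equation}\label{coul}
\Bigl|\int\frac f{\max\{d,t\}}\Bigr|+\|f*w\|_t\le C\sqrt{D[f]/t}.
\end{equation}

\begin{Lem}\label{apriori}
Let $s\le10^{-3}$. Suppose that $\|\phi_\Gamma\|_t\le C(t^{-4}+\sqrt{X(\Gamma)/t})$ for all states and all $t\le4s$. Then every state satisfies
\begin{align}
\phi_\Gamma&\le C\bigl(s^{-3}+X(\Gamma)^{3/7}\bigr)/d\qquad\text{on }\{d\ge s/4\},\label{pot}\\
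\int_{d\ge s/4}\rho_\Gamma/d&\le C\bigl(s^{-4}+\sqrt{X(\Gamma)/s}\bigr).\label{count}
\end{align}
\end{Lem}

\begin{proof}
Away from the nuclei $\phi_\Gamma$ is subharmonic. It is thus at most $C\|\phi_\Gamma\|_t$ on $\{d=3t/2\}$. Comparison with $\sum_jw(\cdot-R_j)$ gives $\phi_\Gamma\le Ct\|\phi_\Gamma\|_t/d$ on $\{d\ge3t/2\}$. We take $t=\min\{s/6,X(\Gamma)^{-1/7}\}$ to get \eqref{pot}. For \eqref{count} we use \eqref{green} with $f\geq0$ equal to $0$ on $\{d\le s/8\}$ and to $\sum_jw(\cdot-R_j)$ on $\{d\ge s/4\}$.
\end{proof}

\subsection{Cutting a state}

Let $J$ be a set of nuclei and let $d_J$ be the distance to $J$, with $d_\emptyset=\infty$. Let $s\le10^{-3}$ and $b=s^{5/4}$. Choose $\chi_\inn^2+\chi_\out^2=1$ with gradients bounded by $C/b$, such that $\chi_\inn=1$ on $\{d_J\le s-b\}$ and $\chi_\inn=0$ on $\{d_J\ge s\}$.

We decompose a state $\Gamma$ into vectors with definite particle number and apply the IMS formula in every variable (cf.\ \cite{Le,OAI}). Then we record the number, positions and spins of the electrons that carry the factor $\chi_\out$. This defines a probability space with expectation $\EE$. An outcome consists of points $x_1,\dots,x_n\in\{d_J\ge s-b\}$ and of the conditional state $\Psi$ of the other electrons. The \emph{core} $\Psi$ is a normalized antisymmetric vector supported in $\{d_J\le s\}$. The joint law of all positions is the same as in $\Gamma$. With $W_\out=\sum_{i<i'\le n}w(x_i-x_{i'})$ we have
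\begin{equation}\label{cut}
X(\Gamma)\ge T_\out+\EE\Bigl[X(\Psi)-\sum_{i\le n}\phi_\Psi(x_i)+W_\out\Bigr]-Cb^{-2}\int_{s-b\le d_J\le s}\rho_\Gamma .
\end{equation}
Here $T_\out=\tr\chi_\out T\chi_\out\gamma$, where $\gamma$ is the one-particle density matrix of $\Gamma$.

Next we smear out the points $x_i$. If $d(x_i)\le1$, we use the rotational average of the uniform distribution on a cube of side $b$ centered at $x_i$. Otherwise we use the uniform distribution on $B(x_i,d(x_i)/2)$. Let $\rho$ be the resulting random density, let $\rho_1\le\rho$ be the part due to the points with $d(x_i)\le1$, and put $m=1/\max\{d,1\}$. For $0<\delta<1$,
\begin{equation}\label{smear}
W_\out\ge D[\rho]-\frac Cb\int m\rho,\qquad T_\out\ge\EE\Bigl[(1-\delta)\int\tau(\rho_1)-\frac C{\delta b^2}\int m\rho\Bigr].
\end{equation}
The first inequality is Newton's theorem. For the second, note that the Neumann kinetic energy of at least $k$ fermions in a cube of side $b$ is not less than
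$$
b^3\tau(k/b^3)-Cb^{-2}k^{4/3}\ge(1-\delta)b^3\tau(k/b^3)-C\delta^{-1}b^{-2}k .
$$
We sum this over a grid of cubes, with $k$ the number of points in the cube that have $d(x_i)\le1$. Then we average over translations and rotations of the grid and use the convexity of $\tau$.

\subsection{Proof of Proposition \ref{screen}}

Let $\mathsf P(r)$ be the following statement: if $X(\Gamma)\le r^{-7+\epsilon}$ and $r\le t\le1/8$, then
$$
\|\phi_\Gamma-\phi^\TF\|_t\le C_0\,t^{-1/2}r^{(-7+\epsilon)/2}.
$$
Suppose that $\mathsf P(r')$ holds for all $r'\le r_1$. The choice $r'=\min\{r_1,t,X(\Gamma)^{-1/(7-\epsilon)}\}$ gives \eqref{resp} with constant $C_0$ for $t\le r_1$. It also gives \eqref{resp} for all $t\le1/8$, with a constant depending on $C_0$ and $r_1$.

We will find $C_0$ and $r_0$, depending only on $K$, such that for $r\le r_0$ the statements $\mathsf P(r')$, $r'\le r/2$, imply $\mathsf P(r)$. In this subsection $C$ may depend on $C_0$, whereas $C'$ may not. The number $r_0$ is chosen last.

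Let $X(\Gamma)\le r^{-7+\epsilon}$. Choose a regular scale $s\in[cr^{1.005},r^{1.005}]$ and let $J$ be the set of nuclei that are heavy at this scale. The hypothesis will not be used if $J=\emptyset$. This is the case for all sufficiently small $r$, so the induction starts. Put
$$
\delta=s^{1/20},\qquad\varkappa=s^{-6.95},
$$
and note that $\varkappa\le Cr^{-6.99}$ is much smaller than $r^{-7+\epsilon}$.

\emph{Step 1. A lower bound on the excess.} We cut $\Gamma$ around $J$ and write $Y=X(\Psi)$. Call a nucleus \emph{exposed} if its cluster does not meet $J$. Exposed nuclei have charge at most $C_*s^{-3}$. Let $V_e$ be their potential, and let $v$ be the same sum with each term restricted to distances at most $b$. Then $\int v^{5/2}\le Cs^{-15/2}b^{1/2}$.

The function $\phi_\Psi-V_e$ is subharmonic on $\{d_J>s/10\}$, and it vanishes if $J=\emptyset$. By \eqref{pot} and the maximum principle,
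\begin{equation}\label{q}
\phi_\Psi-V_e\le C(s^{-3}+Y^{3/7})/d_J\qquad\text{on }\{d_J\ge s/2\}.
\end{equation}
Subharmonicity also gives $\sum_i\phi_\Psi(x_i)\le\int\phi_\Psi\rho+\sum_iv(x_i)$. By the Lieb--Thirring inequality \cite{LT75}, $\delta T_\out-\EE\sum_iv(x_i)\ge-C\delta^{-3/2}\int v^{5/2}\geq-C\varkappa$. By \eqref{count}, the last term in \eqref{cut} is $O(s^{-5.5})$. Thus \eqref{cut} and \eqref{smear} yield $\EE\cX\le X(\Gamma)+C\varkappa$, where
$$
\cX=Y+(1-2\delta)\int\tau(\rho_1)-\int\phi_\Psi\rho+D[\rho]-\frac C{\delta b^2}\int m\rho .
$$

We control $V_e\one_{\{d\le s\}}$ by the term with $\tau$. For the rest of the potential we use \eqref{q} and \eqref{coul}. Since $Y^{6/7}/s$ is at most a small multiple of $Y$ plus $Cs^{-7}$, we find a $C_1\ge1$ with
\begin{equation}\label{crude}
\cX\ge\tfrac12(Y+D[\rho])-C_1s^{-7}.
\end{equation}
In particular, $\EE D[\rho]\le Cs^{-7}$. Call an outcome \emph{tame} if $Y\le4C_1s^{-7}$. For all other outcomes $\cX\ge\frac14(Y+D[\rho])$.

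\emph{Step 2. The exterior problem.} Fix a tame outcome and let $\Omega=\{d_J\ge s+2b\}$. The convex functional
$$
\mathcal F(\rho')=\int\tau(\rho')-\int\phi_\Psi\rho'+D[\rho'],\qquad\rho'\ge0,\quad\supp\rho'\subset\Omega,
$$
is coercive by \eqref{q} and \eqref{coul}. Its minimizer satisfies $\rho_*=P'(\phi_*)\one_\Omega$ with $\phi_*=\phi_\Psi-\rho_**w$, and $\mathcal F(\rho_*)=-\int_\Omega P(\phi_*)-D[\rho_*]$.

On $\{s/2\le d_J\le2s\}$ we have $\phi_*\le\phi_\Psi\le Cs^{-4}$. Since $P'$ is superadditive on $[0,\infty)$, the comparison principle gives
$$
\phi_*\le C\sum_{j\in J}|x-R_j|^{-4}+\sum_{j\text{ exposed}}\phi_j\qquad\text{on }\Omega .
$$
Consequently $\int\rho_*\le Cs^{-3}$ and $\int\rho_*^{5/3}+\int_\Omega P(\phi_*)\le Cs^{-7}$. Also $\phi_*\le Cm$ on $\{d\ge1/2\}$, and $\phi_*\to0$ at infinity. The layer $\{|d_J-s|\le2b\}$ contributes at most $Cbs^{-8}$ to $\int P(\phi_*)$. We combine these bounds with
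\begin{gather*}
-\int\phi_\Psi\rho+D[\rho]=-\int\phi_*\rho-D[\rho_*]+D[\rho-\rho_*],\\
(1-2\delta)\tau(\rho_1)-\phi_*\rho_1\ge-(1+C\delta)P(\phi_*),\qquad\int m\rho\le Cs^{-3}+C\sqrt{D[\rho-\rho_*]},
\end{gather*}
and obtain $\cX\ge Y+\mathcal F(\rho_*)+\frac12D[\rho-\rho_*]-C\varkappa$.

Let $g$ be a normalized radial bump function at scale $b$, supported in $B(0,b)$. The usual coherent state construction \cite{Li81} gives a density matrix with density $\rho_**g^2$ and kinetic energy at most $\int\tau(\rho_*)+Cb^{-2}\int\rho_*$. Its support is disjoint from that of $\Psi$. Adding the corresponding quasi-free state to $\Psi$, we get a state $\Gamma_*$ with
$$
X(\Gamma_*)\le Y+\mathcal F(\rho_*)+Cb^{-2}s^{-3}+\int v\rho_*\le Y+\mathcal F(\rho_*)+C\varkappa .
$$
Hence, with $\cX'=\cX+C\varkappa$,
\begin{equation}\label{gap}
\cX'\ge X(\Gamma_*)+\tfrac12D[\rho-\rho_*].
\end{equation}
Note that $\cX'\ge0$ for all outcomes and that $\EE\cX'\le2r^{-7+\epsilon}$.

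\emph{Step 3. Decay of the deviation.} For a tame outcome let $u=\phi_*-\phi^\TF$. If $J=\emptyset$, then $u=0$. In general $|u|$ is subharmonic in the interior of $\Omega$, because $P'$ is monotone. The $L^1$ norm of $\phi_{\Gamma_*}-\phi_*$ is at most $Cb^2s^{-3}$. We apply the hypothesis to $\Gamma_*$ with $t=s$ and $t=2s$. The mean value inequality and the maximum principle then give
\begin{equation}\label{decay}
|u|\le Cs^{1/2}(\cX'+s^{-7+\epsilon})^{1/2}/d_J\qquad\text{on }\{d_J\ge3s\}.
\end{equation}

If $\cX'\le s^{-7+\epsilon}$, this can be improved. Let $\Theta=K^{-1}s^{1/4}\sum_{j\in J}|x-R_j|^{-17/4}$. On $\{d_J\ge3s\}$ we have $\Delta\Theta\le14d_J^{-2}\Theta$ and $\phi^\TF-\Theta\ge0.8\,S(d_J)$. Moreover, $4\pi P''(0.8\,S(d_J))=18\sqrt{0.8}\,d_J^{-2}\ge16d_J^{-2}$. Thus $\phi^\TF\pm\Theta$ are a supersolution and a subsolution of the equation for $\phi_*$. By \eqref{decay}, $|u|\le Cs^{-4+\epsilon/2}\le\Theta$ on $\{d_J=3s\}$. Therefore
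\begin{equation}\label{barrier}
|u|\le\Theta\le s^{1/4}d_J^{-17/4}\qquad\text{on }\{d_J\ge3s\}.
\end{equation}

For an outcome that is not tame, we apply the argument for \eqref{decay} to $\phi_\Psi-V_e$, which is harmonic on $\{d_J>s\}$. This gives $|\phi_\Psi-\phi^\TF|\le C\sqrt{sY}/d$ on $\{d\ge3s\}$.

\emph{Step 4. Averaging.} By Step 3, \eqref{gap} and \eqref{coul}, every outcome satisfies
$$
\|\phi_\Psi-\rho*w-\phi^\TF\|_t\le C's^{1/4}t^{-17/4}+\bigl(C'+C\sqrt{s/t}\bigr)\sqrt{\cX'/t},\qquad r\le t\le1/8 .
$$
The first term is at most $C't^{-1/2}r^{-7/2+1/800}$, and $1/800>\epsilon/2$.

The expectation of $\phi_\Psi-\rho*w$ differs from $\phi_\Gamma$ only through the smearing. On $\{d\le2t\}$ only points with $d(x_i)\le3t$ contribute to this difference, each by at most $Cb^2$ in $L^1$. By \eqref{coul} there are at most $C\sqrt{tD[\rho]}$ of them. The resulting error is at most $Cb^2t^{-5/2}s^{-7/2}\le Ct^{-1/2}r^{-3.005}$. Taking expectations proves $\mathsf P(r)$ with $C_0=3C'$, provided $r_0$ is small. This proves \eqref{resp}.

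Finally, take $r=r_0$ and $X(\Gamma)\le1$. Then $\EE\cX'\le1+C\varkappa<s^{-7+\epsilon}$. So some outcome has $\cX'\le s^{-7+\epsilon}$, and it is necessarily tame. By \eqref{barrier}, $\phi_*\ge0$ near infinity, so $\Psi$ has at most $Z$ electrons. Hence $E_Z\le E_*+Y\le E_*+C$. \qed

\subsection{Consequences}

Now \eqref{pot} and \eqref{count} hold for all $s\le10^{-3}$. Letting $|x|\to\infty$ in the spherical mean of \eqref{pot}, we see that every state with $N$ electrons satisfies
\begin{equation}\label{charge}
Z-N\le C\bigl(1+X(\Gamma)^{3/7}\bigr).
\end{equation}

\begin{Lem}\label{outer}
Cut $\Gamma$ around all nuclei at a scale $s\le10^{-3}$. Then
$$
T_\out+\EE\Bigl[X(\Psi)+W_\out+s\Bigl(\sum_{i\le n}\frac1{d(x_i)}\Bigr)^2\Bigr]\le C\bigl(X(\Gamma)+s^{-7}\bigr),
$$
and $|\phi_\Psi|\le C(s^{-3}+\sqrt{sX(\Psi)})/d$ on $\{d\ge3s/2\}$.
\end{Lem}

\begin{proof}
By \eqref{coul}, $\sum_i1/d(x_i)\le C\sqrt{D[\rho]/s}$. In \eqref{cut} we apply \eqref{smear} to one half of $W_\out$, \eqref{pot} to $\phi_\Psi(x_i)$, and \eqref{count} to the last term. The attraction is then absorbed as in \eqref{crude}. The second claim follows from \eqref{resp}, since $\phi_\Psi$ is harmonic on $\{d>s\}$.
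\end{proof}

\section{A bound by the square root of the Hamiltonian}\label{s3}

In this section we prove Proposition \ref{root}. We fix the number $N$ of electrons; no constant will depend on it. Let $A=\int\nu\hat\phi$. Up to an additive constant, $A=-\sum_if(x_i)$ with $f=\nu*w$. The function $f$ is harmonic on $\{d<1/16\}$ and satisfies $|\nabla f|\le C(1+d)^{-2}$.

\subsection{Reduction to one cluster}

Let $\Pi_n=\one(2^n\le\cH+1<2^{n+1})$ and $\Pi_{\le n}=\sum_{k\le n}\Pi_k$. Proposition \ref{screen} gives $\|\Pi_{\le n}A\Pi_{\le n}\|\le C2^{n/2}$. We shall prove
\begin{equation}\label{off}
\|\Pi_nA\Pi_{\le n-2}\|\le C2^{n(1/4-1/476)} .
\end{equation}
These two bounds imply $\|\Pi_n(\cH+1)^{-1/4}A(\cH+1)^{-1/4}\Pi_k\|\le C2^{-|n-k|/476}$, and the proposition follows by Schur's test.

We may assume that $n$ is large. Put $\omega=2^{n+1}$ and choose a regular scale $s$ with $\omega\le s^{-5.95}\le C\omega$. The right side of \eqref{off} is then comparable to $s^{3/2}\omega^{1/2}$, that is, to $s^{-1.475}$.

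\begin{Lem}\label{sumrule}
Let $G$ be a real, bounded, symmetric Lipschitz function on $\R^{3N}$. Suppose that $\langle|\nabla G|^2\rangle\le F$ for all unit vectors in the range of $\Pi_{\le n}$. Then $\|\Pi_nG\Pi_{\le n-2}\|\le C\sqrt{F/\omega}$.
\end{Lem}

\begin{proof}
For such vectors and all $\lambda\in\R$,
$$
0\le\langle e^{-i\lambda G}\cH e^{i\lambda G}\rangle\le\omega+\lambda\langle i[\cH,G]\rangle+\lambda^2F/2 .
$$
Hence $Q=\Pi_n[\cH,G]\Pi_{\le n-2}$ has norm at most $\sqrt{2\omega F}$. The two spectral subspaces are separated by a gap $\omega/4$, and $\Pi_nG\Pi_{\le n-2}=\int_0^\infty e^{-t\cH}Qe^{t\cH}\,dt$.
\end{proof}

Consider a cluster that contains a heavy nucleus, and take one of its nuclei as the origin. We use the following smooth radial cutoffs at scale $s$, with values in $[0,1]$.
\begin{itemize}
\item $\theta=\chi^2$ is supported in $\{4s\le|x|\le9s\}$ and equals $1$ on $\{5s\le|x|\le8s\}$. We write $\tth=1-\theta=\tilde\chi^2$, with $\chi$ and $\tilde\chi$ smooth.
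\item $\zeta$ is supported in $\{2s\le|x|\le11s\}$ and equals $1$ on $\{3s\le|x|\le10s\}$.
\item $\zeta_1$ is supported in $B(0,7s)$ and equals $1$ on $B(0,6s)$.
\end{itemize}
Let $f_1=\zeta_1(f-f(0))$ and $B=\sum_i(\tth f_1)(x_i)-\int\tth f_1\rho^\TF$. The Laplacian of $\tth f_1$ is $O(1/s)$ and is supported in $\{4s\le|x|\le5s\}$. So \eqref{green} and \eqref{resp} give
\begin{equation}\label{Bcrude}
|\langle B\rangle|\le Cs^{3/2}\bigl(\langle\cH\rangle+s^{-7+\epsilon}\bigr)^{1/2}.
\end{equation}

Subtract from $f$ the functions $\tth f_1$ of all clusters with a heavy nucleus. The remainder is constant within distance $4s$ of the origin of each such cluster, and its gradient is $O((1+d)^{-2})$. Consider a state of excess at most $\omega$. By \eqref{green}, the $s/4$-neighborhood of any other cluster contains on average at most $Cs^{-3}$ electrons. Together with \eqref{count}, this shows that Lemma \ref{sumrule} applies to the remainder with $F=Cs^{-4}$. Its contribution to \eqref{off} is therefore bounded. It remains to show that
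\begin{equation}\label{goal}
\|\Pi_nB\Pi_{\le n-2}\|\le Cs^{3/2}\omega^{1/2}.
\end{equation}

\subsection{Fixing the density in an annulus}

Put $\ell=s^{1.75}$ and $\sigma=s^{-1.95}$. To a configuration we associate the measure $\mu=\sum_i\zeta(x_i)\delta_{x_i}$. For $k\in\frac\pi{12s}\mathbb Z^3$ let $\sigma_k=\sigma(1+\ell|k|)^3$. Let $Y_1,Y_2,\dots$ be the real and imaginary parts of $\sigma_k^{-1}\int e^{ikx}d\mu$ for the finitely many $k$ with $\sigma_k\le N$.

Choose a smooth $h$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}h(\cdot-j)^2=1$. For integer vectors $y$ put $M_y=\prod_ah(Y_a-y_a)$. Then $\sum_yM_y^2=1$ and
$$
\sum_y|\nabla M_y|^2\le C\sum_a|\nabla Y_a|^2\le C\sigma^{-2}s^3\ell^{-5}\,\#\{i:x_i\in\supp\zeta\}.
$$
By \eqref{count}, unit vectors of excess at most $\omega$ therefore satisfy
\begin{equation}\label{cost}
\Bigl\langle\sum_y|\nabla M_y|^2\Bigr\rangle\le Cs^{-4.85}.
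\end{equation}

We call the support of $M_y$ a \emph{cell}. Let $\mu$ and $\mu'$ come from configurations in the same cell, or be averages of such measures. Their Fourier coefficients differ by at most $C\sigma_k$ for every lattice point $k$; for $\sigma_k>N$ this is trivial. Let $\varphi$ satisfy $|\nabla^j\varphi|\le Cs^{-j}$ for $j\le7$. We cut off $\varphi e^{ikx}$ outside $B(0,11s)$ and expand it into a Fourier series on $[-12s,12s]^3$. The coefficient at $k'$ is $O((1+s|k-k'|)^{-7})$, and so
\begin{equation}\label{pin}
\Bigl|\int\varphi e^{ikx}\,d(\mu-\mu')\Bigr|\le C\sigma(1+\ell|k|)^3\qquad\text{for all }k\in\R^3 .
\end{equation}

\begin{Lem}\label{two}
Let $\psi_\pm$ be unit vectors supported in the same cell, with excesses $X_\pm$, and put $\Xi=X_++X_-+\omega$. Then $|\langle B\rangle_+-\langle B\rangle_-|\le Cs^{3/2}\Xi^{1/2}$.
\end{Lem}

\begin{proof}
By \eqref{Bcrude} we may assume that $X_\pm\le s^{-7+\epsilon}$. Let $\gamma_\pm$ and $\rho_\pm$ be the one-particle density matrices and the densities of $\psi_\pm$, and put
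$$
\Phi_\pm=V-(\tth\rho_\pm)*w,\qquad v=\Phi_+-\Phi_- .
$$
These functions are harmonic on $\{5s<|x|<8s\}$. As in \eqref{green}, $\langle B\rangle_+-\langle B\rangle_-=\frac1{4\pi}\int v\Delta f_1$. The function $\Delta f_1$ is $O(1/s)$, has integral zero and is supported in $\mathcal A_0=\{6s\le|x|\le7s\}$. So it suffices to prove
\begin{equation}\label{field}
\sup_{\mathcal A_0}|\nabla v|\le Cs^{-3/2}\Xi^{1/2}.
\end{equation}

\emph{Step 1. A priori bounds.} We cut $\psi_\pm$ around all nuclei at scale $s$. By Lemma \ref{outer} and the Lieb--Thirring inequality, the kinetic energy in $\{d>s\}$ and $\int_{d>s}\rho_\pm^{5/3}$ are at most $Cs^{-7}$. The measure $\mu$ is a function of the outcome, and so is
$$
\Phi^{\rm far}=\phi_\Psi-\sum_{i\le n}(1-\zeta(x_i))\,w(\cdot-x_i).
$$
This function is harmonic on $\{3s<|x|<10s\}$. By Lemma \ref{outer}, its supremum over $\{3.5s\le|x|\le9.5s\}$ in absolute value has expectation at most $Cs^{-4}$. Since $\Phi_\pm=\EE\Phi^{\rm far}-(\tth\zeta\rho_\pm)*w$, we also have $|\Phi_\pm|\le Cs^{-4}$ there.

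Let $w_\ell\le w$ be the convolution of $w$ with a smooth radial probability density at scale $\ell$. Then $\int|\hat w_\ell|(1+\ell|k|)^6dk\le C/\ell$. For $\varphi,\varphi',\mu,\mu'$ as in \eqref{pin} it follows that
\begin{equation}\label{long}
\Bigl|\iint\varphi(x)\varphi'(x')w_\ell(x-x')\,d(\mu-\mu')(x)\,d(\mu-\mu')(x')\Bigr|\le C\sigma^2/\ell\le C\omega .
\end{equation}
By Young's inequality, for any choice of signs,
\begin{equation}\label{short}
\int\zeta\rho_\pm\,\bigl((w-w_\ell)*\zeta\rho_\pm\bigr)\le Cs^{-42/5}\ell^{7/5}\le C\omega .
\end{equation}
Note also that $\sigma s^{-4}\le C\omega$. Applying \eqref{pin} to the far part of $v$ and \eqref{long}, \eqref{short} to the rest, we obtain
\begin{equation}\label{same}
\Bigl|\int\theta v\,(\rho_+-\rho_-)\Bigr|\le C\omega .
\end{equation}

\emph{Step 2. A variational inequality.} For $0\le\gamma'\le1$ with $\tr(1+T)\gamma'<\infty$ and density $\rho'$ let
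$$
\cR_\pm(\gamma')=\tr\chi T\chi\gamma'-\int\Phi_\pm\theta\rho'+D[\theta\rho'].
$$
We claim that
\begin{equation}\label{var}
\cR_\pm(\gamma_\pm)\le\cR_\pm(\gamma')+X_\pm+C\omega .
\end{equation}
Let $\mathcal I_\pm$ be the expectation in $\psi_\pm$ of the operator obtained from $H$ by the replacements $T\to\tilde\chi T\tilde\chi$, $V\to\tth V$ and $w(x_i-x_{i'})\to\tth(x_i)\tth(x_{i'})w(x_i-x_{i'})$.

On the Fock space over two copies of the one-particle space, take the product of $\psi_\pm$ with the gauge invariant quasi-free state of $\gamma'$. Restrict it to the algebra generated by the operators $a(\tilde\chi u)+a'(\chi u)$, which satisfy the canonical anticommutation relations. The result is a state with one-particle density matrix $\tilde\chi\gamma_\pm\tilde\chi+\chi\gamma'\chi$. Its energy equals $\mathcal I_\pm+\cR_\pm(\gamma')$ plus exchange terms. The latter are negative multiples of $\int\hat w(k)\tr(\gamma_1e^{ikx}\gamma_2e^{-ikx})\,dk$ with $\gamma_1,\gamma_2\ge0$, so they are non-positive. Thus $E_*\le\mathcal I_\pm+\cR_\pm(\gamma')$.

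On the other hand, the IMS formula gives
\begin{align*}
E_*+X_\pm&=\mathcal I_\pm+\tr\chi T\chi\gamma_\pm+O(s^{-5})-\EE\int\theta\Phi^{\rm far}d\mu\\
&\quad+\tfrac12\EE\iint_{x\ne x'}\bigl(1-\tth(x)\tth(x')\bigr)w(x-x')\,d\mu\,d\mu .
\end{align*}
In the term with $\Phi^{\rm far}$ we replace $\mu$ by its mean $\zeta\rho_\pm$. By \eqref{pin} this costs $C\sigma s^{-4}$. In the last term we lower $w$ to $w_\ell$ and add the diagonal, at a cost $Cs^{-3}/\ell$. Next we replace $\mu$ by its mean using \eqref{long}, and we return from $w_\ell$ to $w$ using \eqref{short}. All errors are $O(\omega)$. Hence $E_*+X_\pm\ge\mathcal I_\pm+\cR_\pm(\gamma_\pm)-C\omega$, which proves \eqref{var}.

\emph{Step 3. Response to a displacement.} Let $\gamma_0=\frac12(\gamma_++\gamma_-)$, with density $\rho_0$. Since $\cR_++\cR_-$ is convex, \eqref{same} implies
$$
\cR_+(\gamma_0)+\cR_-(\gamma_0)\le\cR_+(\gamma_+)+\cR_-(\gamma_-)+C\omega .
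$$
Let $\xi$ be a vector field supported in $\{5.5s\le|x|\le7.5s\}$ with $|\nabla^j\xi|\le Cs^{1-j}$ for $j\le3$. For $|\lambda|\le c$ let $\gamma^\lambda$ be the image of $\gamma_0$ under the unitary operator induced by $x\mapsto x+\lambda\xi(x)$.

We have $|\partial_\lambda^2\cR_\pm(\gamma^\lambda)|\le Cs^{-7}$. To see this, change variables and recall that $\chi=1$ near $\supp\xi$. The kinetic term then contributes at most $C$ times the kinetic energy in $\supp\xi$, plus $Cs^{-2}\int\theta\rho_0$. In the potential term we use $|\nabla^2\Phi_\pm|\le Cs^{-6}$. The Coulomb term contributes at most $CD[\theta\rho_0]\le Cs^{-7}$, because $|\xi(x)-\xi(x')|\le C|x-x'|$.

Now we use \eqref{var} with $\gamma'=\gamma^{\lambda}$ for $\cR_+$ and with $\gamma'=\gamma^{-\lambda}$ for $\cR_-$, and add the two inequalities. The first order terms from the kinetic and the Coulomb energy cancel, and we are left with
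$$
\lambda\int\rho_0\,\xi\cdot\nabla v\le C\lambda^2s^{-7}+C\Xi .
$$
The choice $\lambda=\pm(s^7\Xi)^{1/2}=O(s^{\epsilon/2})$ gives
\begin{equation}\label{force}
\Bigl|\int\rho_0\,\xi\cdot\nabla v\Bigr|\le Cs^{-7/2}\Xi^{1/2}.
\end{equation}

\emph{Step 4. Choice of $\xi$.} For $0\le k\le2000$ let $\mathcal A_k$ be the closed $(ks/4000)$-neighborhood of $\mathcal A_0$ and let $a_k=\sup_{\mathcal A_k}|\nabla v|$. Because the cluster contains a heavy nucleus, $\rho^\TF\ge cs^{-6}$ on these sets. By elliptic regularity, $|\nabla^j\rho^\TF|\le C_js^{-6-j}$ there.

Let $k<2000$, $z\in\mathcal A_k$ and let $\mathbf e$ be a unit vector. Take $\xi=s^{-2}\eta(\cdot-z)\,\mathbf e/\rho^\TF$, where $\eta$ is a smooth radial probability density at scale $s$, supported in $B(0,s/8000)$. By the mean value property, $\int\rho^\TF\xi\cdot\nabla v=s^{-2}\mathbf e\cdot\nabla v(z)$. By \eqref{green}, \eqref{resp} and interior estimates for $v$,
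$$
\Bigl|\int(\rho_0-\rho^\TF)\,\xi\cdot\nabla v\Bigr|\le Cs^{-2+\epsilon/2}a_{k+1}.
$$
So \eqref{force} gives $a_k\le Cs^{-3/2}\Xi^{1/2}+Cs^{\epsilon/2}a_{k+1}$. Since $a_{2000}\le Cs^{-5}$, iteration yields $a_0\le Cs^{-3/2}\Xi^{1/2}+Cs^{-4}$. This is \eqref{field}, because $s^{-4}\le Cs^{-3/2}\omega^{1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{root}}

Fix a cell. To each unit vector of finite energy supported in it we assign the closed interval with center $\langle B\rangle$ and radius $Cs^{3/2}\omega^{-1/2}\langle\cH+\omega\rangle$. By Lemma \ref{two} any two of these intervals meet. By \eqref{Bcrude} each of them meets $[-Cs^{-2},Cs^{-2}]$. Hence all these intervals have a common point $g(y)$ with $|g(y)|\le Cs^{-2}$. In other words,
$$
\pm(B-g(y))\le Cs^{3/2}\omega^{-1/2}(\cH+\omega)\qquad\text{as forms on the cell.}
$$

We write $B=\sum_yM_y(B-g(y))M_y+G$ with $G=\sum_yg(y)M_y^2$. By the IMS formula and \eqref{cost}, $\sum_y\langle M_y(\cH+\omega)M_y\rangle\le C\omega$ for unit vectors in the range of $\Pi_{\le n}$. So the first term contributes at most $Cs^{3/2}\omega^{1/2}$ to \eqref{goal}.

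For the second term, $|\nabla G|^2\le Cs^{-4}\sum_y|\nabla M_y|^2$. Lemma \ref{sumrule} and \eqref{cost} bound its contribution by $Cs^{-1.45}\le Cs^{3/2}\omega^{1/2}$. This proves \eqref{goal}, and with it \eqref{off} and the proposition. \qed

\section{A lower bound for separated fragments}\label{s4}

We first note that, for any molecule and $N\le Z$,
\begin{equation}\label{n2}
\bigl(\#\{i:d(x_i)\ge1/16\}\bigr)^2\le C(\cH+1).
\end{equation}
Indeed, cut around all nuclei at the scale $10^{-3}$. The number on the left is at most $n$, and $n\le C(1+X(\Psi)^{3/7})$ by \eqref{charge} applied to the core. Now use Lemma \ref{outer}.

We give each fragment its own electrons and work on the tensor product of the Fock spaces. Let $\cH_\alpha$ and $d_\alpha$ refer to fragment $\alpha$. Let $W_{\alpha\beta}$ be the Coulomb interaction between all charges of $\alpha$ and all charges of $\beta$. Choose smooth $0\le\zeta_\alpha\le1$ equal to $1$ on $\{d_\alpha\le1/16\}$ and supported in $\{d_\alpha\le1/8\}$. The \emph{inner} charge of $\alpha$ consists of its nuclei and of its electrons weighted by $\zeta_\alpha$. The \emph{outer} charge consists of its electrons weighted by $1-\zeta_\alpha$, and we denote their total weight by $n_\alpha$. Let $W^\out_{\alpha\beta}\ge0$ be the interaction of the two outer charges.

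\begin{Lem}\label{inter}
Let $R\ge20$. Suppose that all nuclei and electrons of $\alpha$ have distance at least $R/3$ from the nuclei of $\beta$, and vice versa. On wave functions with this support,
$$
\pm\bigl(W_{\alpha\beta}-W^\out_{\alpha\beta}\bigr)\le\frac CR\bigl(\cH_\alpha+\cH_\beta+n_\alpha^2+n_\beta^2+1\bigr).
$$
\end{Lem}

\begin{proof}
For $d_\alpha(z)\ge1$ the potential $\hat\phi^\inn_\alpha(z)$ of the inner charge equals $\int\nu\hat\phi_\alpha$, where $\nu=-\frac1{4\pi}\Delta(\zeta_\alpha w(z-\cdot))$. By Proposition \ref{root},
\begin{equation}\label{inner}
\pm\hat\phi^\inn_\alpha(z)\le Cd_\alpha(z)^{-1}(\cH_\alpha+1)^{1/2}.
\end{equation}
Fixing the positions of the electrons of $\beta$, we see that the interaction of the inner charge of $\alpha$ with the outer charge of $\beta$ is bounded by $CR^{-1}(\cH_\alpha+1)^{1/2}\otimes n_\beta$. The same holds with $\alpha$ and $\beta$ exchanged.

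Let $\zeta'_\alpha$ be smooth, equal to $1$ on $\{d_\alpha\le1\}$ and supported in $\{d_\alpha\le2\}$. The interaction of the two inner charges is
$$
\iint k(z,z')\,\hat\phi_\alpha^\inn(z)\otimes\hat\phi_\beta^\inn(z')\,dz\,dz',\qquad k=\frac{\Delta_z\Delta_{z'}\bigl[\zeta'_\alpha(z)\zeta'_\beta(z')w(z-z')\bigr]}{(4\pi)^2}.
$$
Here $|k|\le C/R$, and $1\le d_\alpha(z),d_\beta(z')\le2$ on the support of $k$. If $\pm A\le a$ and $\pm A'\le a'$, then $\pm A\otimes A'\le a\otimes a'$. So by \eqref{inner} this interaction is bounded by $CR^{-1}(\cH_\alpha+1)^{1/2}\otimes(\cH_\beta+1)^{1/2}$. The lemma follows from the inequality between the geometric and the arithmetic mean.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Take a unit vector with $Z$ electrons and energy at most $E_Z+1/R$. By Proposition \ref{screen} its excess is bounded. Choose $\sum_\alpha\chi_\alpha^2=1$ with $\chi_\alpha=1$ on $\{d_\alpha\le R/3\}$ and $|\nabla\chi_\alpha|\le C/R$, and localize every electron. This gives a state on the tensor product in which the electron numbers add up to $Z$ and the law of the positions is unch. By \eqref{n2}, the localization error is $O(R^{-2})$ and $\langle n_\alpha^2\rangle\le C$. Lemma \ref{inter} now gives
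$$
E_Z\ge\sum_\alpha E_*^\alpha+(1-C/R)\Bigl\langle\sum_\alpha\cH_\alpha\Bigr\rangle-C/R .
$$
The expectation is at least $\Sigma-\sum_\alpha E_*^\alpha$. This number is at most $C$, by Proposition \ref{screen} and the choice $N_\alpha=Z^\alpha$ in \eqref{sigma}. The claim follows for $R\ge C$.
\end{proof}

\section{Uniform attraction}\label{s5}

In this section constants may also depend on $L$. In the first two subsections we consider a single molecule with nuclei in $B(0,L)$, and we write $X_N=E_N-E_*$ and $I_N=E_{N-1}-E_N$.

\subsection{Localization of ground states}

For $\Lambda\ge L+1$ let $h\ge0$ vanish on $B(0,\Lambda)$, be equal to $\pi/2$ outside $B(0,2\Lambda)$, and satisfy $|\nabla h|\le C/\Lambda$. Put $F_\Lambda=\cos\min\{\sum_ih(x_i),\pi/2\}$. This function vanishes unless all electrons are in $B(0,2\Lambda)$.

\begin{Lem}\label{agmon}
Let $X_N\le M$ and $I_N\ge\iota>0$. There is a real normalized ground state $\psi$ with $N$ electrons such that, for $\Lambda\ge L+1$,
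$$
\int_{|x|\ge\Lambda}\rho_\psi+\bigl(1-\|F_\Lambda\psi\|^2\bigr)+\langle F_\Lambda\psi,(H-E_N)F_\Lambda\psi\rangle\le Ce^{-c\Lambda}.
$$
Here $c$ and $C$ also depend on $M$ and $\iota$.
\end{Lem}

\begin{proof}
The ground state exists by the HVZ theorem. We follow Agmon's method. Let $Y_x$ and $\phi_x$ be the excess and the potential of the conditional state of $N-1$ electrons, given that one electron is at $x$. We test the eigenvalue equation with $\sum_ig(x_i)^2\psi$, where $g$ is bounded and Lipschitz, and drop the kinetic energy of the selected electron. This gives
$$
\int g^2\rho_\psi\,\bigl(Y_x-X_N-\phi_x(x)\bigr)\,dx\le\frac12\int|\nabla g|^2\rho_\psi .
$$
We have $Y_x-X_N\ge\iota$. By \eqref{pot}, $\phi_x(x)\le C(1+Y_x)/d(x)\le C(Y_x-X_N)/d(x)$ for $d(x)\geq1$. Hence the bracket is at least $\iota/2$ for $|x|\ge\Lambda_0$, where $L+1\le\Lambda_0\le C$.

Take $g=\min\{(|x|-\Lambda_0)_+,1\}\min\{e^{a|x|},k\}$ with $a^2=\iota/2$. By \eqref{count}, the region $\{L+1\le|x|\le\Lambda_0+1\}$ has mass at most $C$. Letting $k\to\infty$ bounds the first term in the lemma. The second term is at most the first. The third equals $\frac12\langle|\nabla F_\Lambda|^2\rangle\le\frac12\int|\nabla h|^2\rho_\psi$.
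\end{proof}

\begin{Lem}\label{bind}
If $1\le N\le Z$ and $X_N\le M$, then $I_N\ge c$, where $c$ also depends on $M$.
\end{Lem}

\begin{proof}
Let $N_0\le N$ be the largest integer such that $N_0=0$ or $I_{N_0}\ge1$. Then $X_{N_0}\le M+Z-N_0$. By \eqref{charge}, both $Z-N_0$ and $X_{N_0}$ are bounded.

Let $N_0\le N'<N$, and suppose that $N'=0$ or that $I_{N'}$ has already been bounded from below. Take the normalized state $F_\Lambda\psi$ of Lemma \ref{agmon} with $N'$ electrons, or the vacuum if $N'=0$. As in Zhislin's proof of binding, add an electron in a radial orbital supported in $\{3\Lambda\le|x|\le4\Lambda\}$. Since $Z-N'\ge1$, Newton's theorem gives
$$
I_{N'+1}\ge(4\Lambda)^{-1}-C\Lambda^{-2}-Ce^{-c\Lambda}.
$$
This is a positive constant for suitable $\Lambda$. We reach $I_N$ after a bounded number of steps.
\end{proof}

\subsection{A dipole excitation of bounded energy}

Let $N=Z$ and $H_0=H-E_Z$. By Proposition \ref{screen} and Lemma \ref{bind}, Lemma \ref{agmon} applies. Multiplying the ground state by the total dipole moment produces a vector with $H_0$-energy $Z/2$. To avoid this growth we displace only electrons that are away from the nuclei. We write $x^{(1)}$ for the first coordinate of $x$.

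\begin{Lem}\label{dipole}
For $\Lambda\ge C$ there are real, orthogonal vectors $\psi_0=F_\Lambda\psi$ and $\psi_1$, with all electrons in $B(0,2\Lambda)$, such that
$$
\|\psi_1\|+\|H_0^{1/2}\psi_1\|\le C,\qquad\Bigl|\Bigl\langle\psi_1,\sum_ix_i^{(1)}\psi_0\Bigr\rangle\Bigr|\ge c .
$$
\end{Lem}

\begin{proof}
\emph{Step 1.} We find a constant $0<t\le10^{-3}$ such that the set
$$
\mathcal S=\{x:|x^{(1)}-R_j^{(1)}|\ge2t\text{ for all }j\}
$$
satisfies $\int_{\mathcal S}\rho_\psi\ge1/2$.

Suppose that some nucleus is heavy at a scale $t_1$. Within distance $Ct_1$ of it there is a ball of radius $t_1$ which lies in $\mathcal S$ for all $t\le t_1$. By \eqref{green} and \eqref{resp}, the mass in this ball is at least $ct_1^{-3}-Ct_1^{-3+\epsilon/2}$. We fix $t_1$ so small that this exceeds $1$.

If no nucleus is heavy at scale $t_1$, then $Z\le C$ and the kinetic energy of $\psi$ is bounded. Hence $\int|\nabla\rho_\psi|\le C$, and the complement of $\mathcal S$ has mass at most $Ct$. This is less than $1/2$ for small $t$.

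\emph{Step 2.} Let $G$ be a smooth function of $x^{(1)}$ with $G(0)=0$ and $0\le G'\le1$. We require $G'=1$ on $\mathcal S$ and $G'=0$ within distance $t$ of every $R_j^{(1)}$. Let $g$ be the product of $G$ with a smooth cutoff between the radii $\Lambda_1$ and $2\Lambda_1$, and let $\xi=\nabla g$. By Step 1 and Lemma \ref{agmon} we can fix $\Lambda_1\le C$ such that $\int\rho_\psi\xi^{(1)}\ge1/4$ and $\xi=0$ on $\{d\le t\}$. Put
$$
\mathcal D=\sum_i\bigl(\xi(x_i)\cdot\nabla_i+\tfrac12\operatorname{div}\xi(x_i)\bigr).
$$

Let $U_\lambda$ be the unitary operator induced by $x\mapsto x+\lambda\xi(x)$ in all variables. We cut $\psi$ around all nuclei at scale $t/4$. Only the points $x_1,\dots,x_n$ are moved, and the number of those in $\supp\xi$ is $n_\xi\le C\sum_{i\le n}1/d(x_i)$. We change variables as in Step 3 of the proof of Lemma \ref{two} and use both parts of Lemma \ref{outer}. For small $\lambda$ this gives
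$$
\bigl|\partial_\lambda^2\langle U_\lambda\psi,HU_\lambda\psi\rangle\bigr|\le CT_\out+C\,\EE\bigl[W_\out+n_\xi(1+X(\Psi)^{1/2})\bigr]\le C .
$$
The energy is minimal at $\lambda=0$ and $H_0\psi=0$. So $\|H_0^{1/2}(U_\lambda\psi-\psi)\|\le C|\lambda|$, and letting $\lambda\to0$ gives $\|H_0^{1/2}\mathcal D\psi\|\le C$. Moreover, $\mathcal D\psi=-H_0\sum_ig(x_i)\psi$. Therefore, by \eqref{count},
$$
\|\mathcal D\psi\|^2\le\|H_0^{1/2}\mathcal D\psi\|\,\Bigl\|H_0^{1/2}\sum_ig(x_i)\psi\Bigr\|\le C\Bigl(\int|\xi|^2\rho_\psi\Bigr)^{1/2}\le C .
$$

\emph{Step 3.} For $\Lambda\ge2\Lambda_1$ the operators $\mathcal D$ and $F_\Lambda$ commute. Let $\psi_1=F_\Lambda\mathcal D\psi=\mathcal D\psi_0$. We use the IMS formula for the pair $F_\Lambda$, $(1-F_\Lambda^2)^{1/2}$ and apply \eqref{count} to $\mathcal D\psi$. This gives $\|H_0^{1/2}\psi_1\|\le C$. Since $\mathcal D$ is real and antisymmetric, $\langle\psi_1,\psi_0\rangle=0$ and
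$$
\Bigl\langle\psi_1,\sum_ix_i^{(1)}\psi_0\Bigr\rangle=-\frac12\Bigl\langle\psi,F_\Lambda^2\sum_i\xi^{(1)}(x_i)\,\psi\Bigr\rangle .
$$
Because $\EE n_\xi^2\le C$, removing the factor $F_\Lambda^2$ changes the right side by at most $Ce^{-c\Lambda}$. Its modulus is thus at least $1/8-Ce^{-c\Lambda}$.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}

Comparison with the choice $N_\alpha=Z^\alpha$ shows that $X^\alpha_{N_\alpha}\le C$ for all $\alpha$. If $1\le N_\alpha\le Z^\alpha$, then $I^\alpha_{N_\alpha}\ge c$ by Lemma \ref{bind}. If $N_\alpha>Z^\alpha$, then $N_\beta<Z^\beta$ for some $\beta$, and minimality gives $I^\alpha_{N_\alpha}\ge I^\beta_{N_\beta+1}\ge c$. So Lemma \ref{agmon} applies to every fragment that has electrons. We take $\Lambda=R/8$ and rotate each fragment together with its wave functions. A bar denotes the average over independent rotations of two fragments.

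If some fragment is charged, we choose $\alpha$ and $\beta$ with charges of opposite sign and take the product of their normalized cut-off ground states. By Newton's theorem the averaged interaction is at most $-1/R$. The cutoffs cost $Ce^{-cR}$, and the claim follows.

If all fragments are neutral, we choose any $\alpha\ne\beta$ and write $W=W_{\alpha\beta}$. The two electron clouds have distance at least $R/2$, so $W^\out_{\alpha\beta}\le2n_\alpha n_\beta/R$. Lemma \ref{inter} and \eqref{n2} give $\pm W\le CR^{-1}(\cH_\alpha+\cH_\beta+1)$. Hence all matrix elements of $W$ between the vectors
$$
u_0=\psi_0^\alpha\otimes\psi_0^\beta,\qquad u_1=\psi_1^\alpha\otimes\psi_1^\beta
$$
from Lemma \ref{dipole} are bounded.

Put $\mathcal V=\langle u_1,Wu_0\rangle\in\R$ and $u=u_0-\kappa\mathcal Vu_1$, with a small constant $\kappa>0$. The supports of the two clouds are disjoint, so antisymmetrization does not change the energy quotient of $u$. We have $0<\|u\|\le C$ and
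$$
\langle u,(H_0^\alpha+H_0^\beta+W)u\rangle\le\langle u_0,Wu_0\rangle-(2\kappa-C\kappa^2)\mathcal V^2+Ce^{-cR}.
$$
By neutrality and Newton's theorem, the first term on the right has average zero.

The number $\mathcal V$ is the Coulomb interaction of two transition densities supported in balls of radius $R/4$. Their dipole moments $p_\alpha$ and $p_\beta$ have length at least $c$, by Lemma \ref{dipole}. The terms in the convergent multipole expansion of $\mathcal V$ are matrix coefficients of inequivalent irreducible representations of $SO(3)\times SO(3)$, so they are mutually orthogonal. Keeping only the dipole--dipole term, we find
$$
\overline{\mathcal V^2}\ge\tfrac23|p_\alpha|^2|p_\beta|^2R^{-6}\ge cR^{-6}.
$$
Thus for $R\ge C$ there is an orientation for which the energy of $u$ is at most $E^\alpha_{N_\alpha}+E^\beta_{N_\beta}-cR^{-6}$. \qed

\end{document}
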